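\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\Af}{\mathbf{A}_{\mathrm{f}}}
\newcommand{\Gf}{G_{\mathrm{f}}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\LL}{\mathcal{L}}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\begin{document}

\setcounter{tocdepth}{1}
\title{Negative curvature and smooth structures on finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large dimension we construct two closed, negatively curved Riemannian manifolds that are homeomorphic but have no diffeomorphic finite covers. Thus the Lawson--Yau conjecture fails even up to commensurability.

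The two manifolds are distinguished by a torsion Pontryagin class. To see that it survives in all finite covers, we restrict it to a union of divisors in a ball quotient, and then apply an automorphism of the complex numbers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a closed Riemannian manifold of negative sectional curvature and dimension at least $5$. Its fundamental group determines it up to homeomorphism \cite{FJrigid}, but not up to diffeomorphism \cite{FJexotic}. In the examples known so far, however, the difference between the smooth structures disappears in a finite cover. Our goal is to show that it need not.

\subsection{The question}
Lawson and Yau conjectured that closed negatively curved manifolds with isomorphic fundamental groups are diffeomorphic \cite[Problem 12]{Yau}. Farrell and Jones \cite{FJexotic} disproved this, by putting a negatively curved metric on the connected sum of a hyperbolic manifold and an exotic sphere. Many other examples have followed; see \cite{FJcomplex, OntanedaPL}, the survey \cite{Kasilingam}, and, for recent work, \cite{BasuBiswas}.

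An exotic sphere has finite order under connected sum, so the examples of \cite{FJexotic} become standard in any cover of suitably divisible degree. Exotic tori also become standard in a finite cover \cite[\S 15A]{WallBook}. This leaves the following ``virtual'' form of the conjecture, which to my knowledge has remained open:
\begin{quote}
{\em Do two closed negatively curved manifolds with isomorphic fundamental groups always have diffeomorphic finite covers?}
\end{quote}
The answer is no.

\begin{theorem}\label{main}
For every sufficiently large $n$ there are closed, connected Riemannian $n$-manifolds $X, X'$ of negative sectional curvature such that:
\begin{itemize}
\item[(i)] $X$ and $X'$ are homeomorphic;
\item[(ii)] $X$ is stably parallelizable;
\item[(iii)] the second Pontryagin class of every finite cover of $X'$ is nonzero modulo $7$.
\end{itemize}
In particular, no finite cover of $X$ is diffeomorphic to a finite cover of $X'$.
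\end{theorem}

Sullivan showed that every closed real hyperbolic manifold has a stably parallelizable finite cover (\cite{Sullivan}; see also \cite{Okun}). The simplest case of our construction shows that in variable curvature one cannot even get rid of $w_2$:

\begin{theorem}\label{spin}
For every $n \geq 8$ there is a closed Riemannian $n$-manifold of negative sectional curvature, all of whose finite covers have $w_2 \neq 0$.
\end{theorem}

\subsection{Why finite covers usually help}\label{good}
Suppose that $\pi_1 X$ is good in the sense of Serre \cite[I.2.6]{SerreCG}, so that every class of positive degree on $X$, with finite coefficients, dies in a finite cover. The difference of two smooth structures is a map $X \to \mathrm{Top}/\mathrm{O}$, and the target has finite homotopy groups \cite{KS}. By obstruction theory, the two structures become concordant, and so diffeomorphic, in a finite cover.

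This applies to many of the standard sources of examples. Virtually compact special groups are good \cite{Schreve}, and Lafont and Ruffoni \cite{LR1} have shown that even the groups produced by strict hyperbolization are of this type. So the first task is to find {\em some} negatively curved space with a torsion class that no finite cover can kill. This is a statement about all finite quotients of a group, and we will prove it without knowing what those quotients are.

\subsection{An example: four hyperplanes}\label{example}
Here, informally, is how this goes in the case needed for Theorem \ref{spin}. Take a compact tetrahedron in real hyperbolic $3$-space, and complexify its faces. We get four hyperplanes in the complex $3$-ball, whose union is homotopy equivalent to $S^2$. If they are defined over $\Q(\sqrt{2})$ in a suitable way, their image in a compact ball quotient lies on a singular algebraic surface $Z_2$. A $2$-sphere lifts to every cover, and so $Z_2$ carries a class in $H^2(Z_2, \Z/2)$ that never dies. Of course, the same $2$-sphere prevents $Z_2$ from being negatively curved.

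Now apply an automorphism of $\C$ that changes the sign of $\sqrt{2}$. The result is a surface $Z_1$ inside another ball quotient. There the tetrahedron cannot exist, because its Gram matrix would be indefinite at a place where the hermitian form is definite. At deep congruence level, this forces the triple points of $Z_1$ to be far apart, and $Z_1$ becomes quasiconvex. On the other hand, finite covers and their mod $2$ cohomology are algebraic notions, and cannot tell $Z_1$ from $Z_2$.

The general form of this argument is Proposition \ref{persist}, proved in \S \ref{sec:conj}. It gives a negatively curved manifold with convex boundary. The second task is to embed such a manifold in a closed one, keeping control of the tangent bundle and the fundamental group; this is Proposition \ref{closeup}, proved in \S \ref{sec:close}.

\subsection{Relation to earlier work}
That conjugate varieties can have different topology is a discovery of Serre \cite{SerreConj}; for Shimura varieties see Milne and Suh \cite{MilneSuh}. Separating totally geodesic hypersurfaces by congruences goes back to Millson \cite{Millson}. The $7$-torsion vector bundle that we use is Milnor's \cite[\S 9]{Milnor}, and Lemma \ref{bundle} is a version, with boundary, of a theorem of Anderson \cite{Anderson}.

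The construction of \S \ref{sec:close} is a form of Ontaneda's Riemannian hyperbolization \cite{OntanedaRH}, which builds on Charney--Davis \cite{CD} and Gromov--Thurston \cite{GT}. The idea of using it to close up a prescribed end is also Ontaneda's, and has been exploited in \cite{Belegradek, LR2}. We quote his theorem on normal smoothings, but we construct the metric in full, since we have to do so for two smooth structures at once and to follow the tangent bundle.

The parallel question of whether an aspherical manifold becomes triangulable in a finite cover is raised, for certain examples, in \cite{LR2}. A word-hyperbolic group that is not residually finite has recently been announced in \cite{OpenAI}; we make no use of it.

\subsection{Further questions}
\begin{itemize}
\item[(a)] The dimension in Theorem \ref{main} is large, and I have made no attempt to reduce it. What happens in dimensions $5$ and $6$, where the only obstruction lies in $H^3(X, \Z/2)$?
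\item[(b)] Can one of the two manifolds be taken to be locally symmetric? By \S \ref{good}, this needs a cocompact lattice of rank one that is not good.
\item[(c)] Can the curvature be pinched arbitrarily close to $-1$? Our examples start from complex hyperbolic manifolds, and the proof gives no such control.
\end{itemize}

\subsection{Notation}
``Negatively curved'' refers to sectional curvature. A {\em convex manifold} is a compact, connected, negatively curved Riemannian manifold whose boundary is nonempty and strictly convex (that is, has positive definite second fundamental form). Covering spaces are nonempty. For a square matrix $S$ and a set $I$ of indices, $S_I$ is the corresponding principal submatrix. Three curvature computations have been put in the Appendix.

\section{Reduction to two propositions}

We state the two main steps, and deduce the theorems from them.

\subsection{}\label{gram}
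Let $S$ be a real symmetric $r \times r$ matrix of signature $(r-1,1)$, with positive diagonal entries and with all principal minors nonzero. Attach to it the simplicial complex
$$K(S) = \{ I \subset \{1, \dots, r\} : S_I \mbox{ is positive definite}\}.$$
Neither the hypotheses on $S$ nor the complex $K(S)$ are affected by a small perturbation of $S$.

\begin{prop}\label{persist}
Suppose that $K = K(S)$ is simply connected. Then there is a convex manifold $W$, which is a domain in a complex hyperbolic manifold of complex dimension $r-1$, and a map $\nu: W \to K$, such that
$$H^*(K, \Z/m) \longrightarrow H^*(W', \Z/m)$$
is injective for every $m$ and every finite cover $W' \to W$.
\end{prop}

\begin{prop}\label{closeup}
Let $T$ be a convex $n$-manifold, $n \geq 3$.
\begin{itemize}
\item[(i)] There is a smooth embedding of $T$ in a closed, connected, negatively curved $n$-manifold $X$, which is stably parallelizable if $T$ is.
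\item[(ii)] Let $T'$ be a second convex $n$-manifold. Suppose that $\partial T$ and $\partial T'$ are connected and PL homeomorphic, and that $\pi_1 \partial T \to \pi_1 T$ and $\pi_1 \partial T' \to \pi_1 T'$ are isomorphisms. Then the manifolds $X, X'$ of (i) can be chosen with $\pi_1 X \simeq \pi_1 X'$.
\end{itemize}
\end{prop}

We will also use Lemma \ref{bundle}: the disc bundle of any vector bundle over a convex manifold, with its corners rounded, carries a metric making it a convex manifold.

\subsection{The propositions imply Theorem \ref{spin}}
Write $\mathbf{1}$ for the column vector with all entries $1$. Take $r=4$ and $S = \mathrm{Id} - \frac{2}{7} \mathbf{1}\mathbf{1}^t$. The eigenvalues of $S_I$ are $1$ and $1 - 2|I|/7$, so $K(S)$ is the boundary of a tetrahedron. Let $y$ generate $H^2(K, \Z)$. Over the $6$-manifold $W$, take the complex line bundle with Chern class $c_1(W) + \nu^* y$, and add a trivial bundle of rank $n-8$. The disc bundle $T$ has $w_2 = \nu^* y \bmod 2$, which is nonzero on every finite cover of $T$. Now embed $T$ in a closed manifold by Proposition \ref{closeup}(i). \qed

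\begin{lemma}\label{moore}
There is a matrix $S$ as in \S \ref{gram} such that $K(S)$ is simply connected and $8$-dimensional, and $H^8(K(S), \Z) \simeq \Z/7$.
\end{lemma}

\begin{proof}
Let $M$ be a flag triangulation (for example, a barycentric subdivision) of the Moore space $S^7 \cup_7 e^8$, with vertices $1, \dots, r$; certainly $r \geq 10$. Define a symmetric matrix $B$ by $B_{ii} = -1/9$ and, for $i \neq j$, by $B_{ij} = 0$ or $1$ according as $\{i,j\}$ is or is not an edge of $M$. For small $\epsilon > 0$ put
$$A = 9(\mathrm{Id} - \epsilon B), \qquad S = A - \mathbf{1}\mathbf{1}^t.$$
Since $A$ is positive definite, $S_I$ has at most one eigenvalue $\leq 0$. Moreover
$$\frac{\det S_I}{\det A_I} = 1 - \mathbf{1}^t A_I^{-1} \mathbf{1} = 1 - \frac{|I|}{9} - \frac{\epsilon}{9} \sum_{i,j \in I} B_{ij} + O(\epsilon^2).$$
This is positive for $|I| \leq 8$ and negative for $|I| \geq 10$. For $|I| = 9$ the sum of the $B_{ij}$ is $-1$ if $I$ is a simplex of $M$, and is at least $1$ otherwise. So $S$ is as in \S \ref{gram}, and $K(S)$ is the union of $M$ with the full $7$-skeleton on its vertices. This is simply connected, and has the same $H^8$ as $M$.
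\end{proof}

\subsection{The propositions imply Theorem \ref{main}}
Take $S$ from Lemma \ref{moore}, and $\nu: W \to K$ from Proposition \ref{persist}. Let $y$ generate $H^8(K, \Z)$. By Hopf's theorem $y$ is represented by a map $K \to S^8$, whose composite with the degree $7$ self-map of $S^8$ is null-homotopic.

The generator of $\pi_8 B\mathrm{O} \simeq \Z$ has $p_2 = \pm 6$, and its image in $\pi_8 B\mathrm{PL} \simeq \Z \oplus \Z/4$ is divisible by $7$ (see \cite{Brumfiel}, and \cite[\S 9]{Milnor}). Pulling it back, we get a stable vector bundle $\xi$ on $K$ such that
$$p_2(\xi) = \pm 6 y, \quad \mbox{and $\xi$ is trivial as a stable PL bundle.}$$

Let $n \geq 4r$, so that $n \geq 2 \dim W + 4$. There are vector bundles of rank $n - \dim W$ on $W$ in the stable classes $-TW$ and $\nu^* \xi - TW$. Let $T$ and $T'$ be their disc bundles, made convex by Lemma \ref{bundle}. Then $T$ is stably parallelizable, whereas the stable tangent bundle of $T'$ is $\nu^* \xi$.

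Both are thickenings of $W$: the inclusion of $W$ is a simple homotopy equivalence, and the boundary is connected and has the same fundamental group. In dimensions greater than $2 \dim W$, PL thickenings are classified by their stable PL tangent bundle \cite[\S 5]{WallThick}. Therefore $T$ and $T'$ are PL homeomorphic, and so are their boundaries.

Proposition \ref{closeup} now gives closed negatively curved $X \supset T$ and $X' \supset T'$, with isomorphic fundamental groups and with $X$ stably parallelizable. Being aspherical, they are homotopy equivalent. By \cite[Theorem 0.1]{FJrigid}, a closed manifold homotopy equivalent to a closed nonpositively curved manifold of dimension $\geq 5$ is homeomorphic to it. This proves (i) and (ii). Finally, a finite cover of $X'$ contains a finite cover $W'$ of $W$, and its Pontryagin class restricts on $W'$ to the pullback of $\pm 6y$. By Proposition \ref{persist} that is nonzero modulo $7$. \qed

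\section{Conjugate arrangements}\label{sec:conj}

In this section we prove Proposition \ref{persist}, following the outline of \S \ref{example}. Objects with subscript $2$ will contain a copy of $K$; objects with subscript $1$ will have good geometry.

\subsection{Two ball quotients}
Let $F = \Q(\sqrt{2})$, with real places $v_1, v_2$ and finite adeles $\Af$, and let $E = F(\sqrt{-1})$. By weak approximation we may suppose that $S$ has entries in $F$, that its image under $v_2$ is as in \S \ref{gram} and gives the complex $K$, and that its image under $v_1$ is positive definite.

Let $V_2$ be the hermitian space over $E$ with basis $x_1, \dots, x_r$ and Gram matrix $S$. It has signature $(r-1,1)$ at $v_2$ and is positive definite at $v_1$. More generally, let $V_j$ have signature $(r-1,1)$ at $v_j$ and be positive definite at the other real place. Write $G_j$ for its unitary group and $\BB_j$ for the ball of negative lines at $v_j$, with the metric of curvature in $[-4,-1]$. For a small enough open compact subgroup $U \subset G_j(\Af)$,
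$$\Sh_j(U) = G_j(F) \backslash \BB_j \times G_j(\Af) / U$$
is a smooth projective variety. Each component is the quotient of $\BB_j$ by a cocompact lattice acting freely. Since the center of $G_j(F)$ is discrete in $G_j(\Af)$, the inverse limit of these sets over $U$ is
$$\Sh_j = G_j(F) \backslash \BB_j \times G_j(\Af).$$

We use the following case of Langlands' conjecture on the conjugation of Shimura varieties, a theorem of Milne--Shih, Borovoi and Milne. See \cite[Theorem II.4.2]{Milne} for the general statement, and \cite[Appendix C]{Liu} for unitary groups.

\begin{theorem}\label{langlands}
Given $V_2$, there exist a space $V_1$ as above, an isometry $V_1 \otimes_F \Af \simeq V_2 \otimes_F \Af$, and an automorphism $\tau$ of the field $\C$, with the following property. Identify $G_1(\Af)$ and $G_2(\Af)$ by the isometry, and call this group $\Gf$. Then there are isomorphisms of complex varieties
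$$\tau \Sh_2(U) \simeq \Sh_1(U),$$
compatible with change of $U$ and with the action of $\Gf$.
\end{theorem}

In particular $\tau$ induces a $\Gf$-equivariant bijection $\Sh_2 \to \Sh_1$. It is not, of course, continuous.

\subsection{The divisors}\label{divisors}
Let $s_i \in \Gf$ be the reflection of order two in $x_i$. Define $Z_j^i \subset \Sh_j(U)$ to be the image of the fixed set of $s_i$ on $\Sh_j$, and put $Z_j = \bigcup_i Z_j^i$.

Let us make this explicit. The point $(z,g)$ of $\Sh_j$ is fixed by $s_i$ exactly when $g s_i g^{-1}$ belongs to $G_j(F)$ and fixes $z$. In that case $g s_i g^{-1}$ is the reflection $s_\ell$ in a line $\ell \subset V_j$, which is isometric to $E x_i$ at all finite places. Now $S_{ii}$ is totally positive, and $\ell$ is positive at the place where $V_j$ is definite. By Hilbert reciprocity it is also positive at $v_j$. So the fixed set of $s_\ell$ in $\BB_j$ is a complex hyperplane $\ell^\perp$.

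Thus the preimage of $Z_j^i$ in $\BB_j \times \{g\}$ is the union of those $\ell^\perp$ for which
\begin{equation}\label{color}
s_\ell = g u s_i u^{-1} g^{-1} \quad \mbox{for some } u \in U.
\end{equation}
We call these the hyperplanes {\em of color $i$}. The elements \eqref{color} lie in a compact subset of $\Gf$, so the hyperplanes form a locally finite family. Hence $Z_j^i$ is a closed analytic, and so algebraic, subvariety. By equivariance,
\begin{equation}\label{conjugate}
\tau Z_2^i = Z_1^i \qquad (1 \leq i \leq r).
\end{equation}

\begin{lemma}\label{separate}
There is a constant $D_0 > 0$, depending only on $S$, with the following property. Let $R>0$, and let $U$ be small enough in terms of $R$. Consider, for any $g$, the colored hyperplanes in $\BB_1 \times \{g\}$ that meet a given closed ball of radius $R$. Then:
\begin{itemize}
\item[(a)] there is at most one of each color, and the colors that occur form a simplex of $K$;
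\item[(b)] unit normal vectors $e, e'$ to any two of them satisfy $1 - |(e,e')|^2 \geq D_0$.
\end{itemize}
\end{lemma}

\begin{proof}
For anisotropic lines $\ell_1, \dots, \ell_k$, spanned by $y_1, \dots, y_k$, set
$$D(\ell_1, \dots, \ell_k) = \frac{\det\big( (y_a, y_b) \big)}{\prod_a (y_a, y_a)} = \mathrm{trace} \ \wedge^k \Big( \sum_a \frac{1 - s_{\ell_a}}{2} \Big).$$
The second expression is a polynomial in the reflections, and is unchanged by simultaneous conjugation.

Let $\ell_1^\perp, \dots, \ell_k^\perp$ meet the given ball and have colors $i_1, \dots, i_k$, where $k \leq r$. I claim that
\begin{equation}\label{equalgram}
D(\ell_1, \dots, \ell_k) = D(Ex_{i_1}, \dots, Ex_{i_k}) \quad \mbox{in } F.
\end{equation}
Indeed, given $N$, \eqref{color} shows that the two sides differ by an element of $N \Z[\sqrt{2}]$ once $U$ is small enough. At $v_2$ the left side lies in $[0,1]$, because $V_1$ is definite there. At $v_1$ it is bounded in terms of $R$, because we may move the center of the ball to a fixed point, and then the unit normals lie in a fixed compact set. For $N$ large this forces \eqref{equalgram}.

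If two of our hyperplanes have the same color, we get $D(\ell_1, \ell_2) = 0$, and so $\ell_1 = \ell_2$ by definiteness at $v_2$. If $I$ is the set of colors that occur, \eqref{equalgram} shows that all principal minors of $S_I$ are $\geq 0$ at $v_2$. They are nonzero, so $I \in K$. Finally, (b) is the case $k=2$ of \eqref{equalgram}, read at the place $v_1$, where $S$ is positive definite.
\end{proof}

From now on $U$ is as in the Lemma. The value of $R$ will be fixed in \S \ref{makeW}.

\subsection{Classes that survive}\label{survive}
Suppose that a space $Y$ is covered by subspaces $Y^1, \dots, Y^r$, either all open or all subcomplexes, and that $Y^I = \bigcap_{i \in I} Y^i$ is empty unless $I \in K$. The cohomology of $Y$ is computed by the Mayer--Vietoris double complex, which receives a map from the simplicial cochains of $K$ (a cochain gives a constant function on each $Y^I$). So there is a map
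\begin{equation}\label{edge}
H^*(K, \Z/m) \longrightarrow H^*(Y, \Z/m),
\end{equation}
natural for maps that respect the covers. For the cover of $K$ by open stars it is the identity. When the $Y^i$ are closed subvarieties of a complex variety, the same construction can be made in {\'e}tale cohomology, and the two agree by the comparison theorem \cite[XVI.4]{SGA4}. By Lemma \ref{separate}(a) and \eqref{conjugate}, all this applies to $Z_1$, to $Z_2$, and to finite covers of their components.

Let $\mathcal{A} \subset \BB_2$ be the union of the hyperplanes $\mathcal{A}^i = x_i^\perp$. The intersection $\mathcal{A}^I$ is a ball if $S_I$ is positive definite at $v_2$, and is otherwise empty. So $\mathcal{A}$ is homotopy equivalent to $K$, and \eqref{edge} is an isomorphism for $\mathcal{A}$. The map $z \mapsto (z,1)$ carries $\mathcal{A}^i$ into $Z_2^i$. Let $Z_2^\circ$ be the connected component of $Z_2$ containing the image of $\mathcal{A}$, and let $Z_1^\circ = \tau Z_2^\circ$, a connected component of $Z_1$.

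\begin{lemma}\label{inject}
For every finite cover $Y_1 \to Z_1^\circ$, the map $H^*(K, \Z/m) \to H^*(Y_1, \Z/m)$ is injective.
\end{lemma}

\begin{proof}
By the Riemann existence theorem \cite[XII.5]{SGA1}, $Y_1$ is a finite {\'e}tale cover. It is therefore $\tau Y_2$ for a finite {\'e}tale cover $Y_2 \to Z_2^\circ$, and by the {\'e}tale description of \eqref{edge} it suffices to prove injectivity for $Y_2$. Since $\mathcal{A}$ is simply connected, the map $\mathcal{A} \to Z_2^\circ$ lifts to $Y_2$. The composite $H^*(K) \to H^*(Y_2) \to H^*(\mathcal{A})$ is an isomorphism.
\end{proof}

\subsection{Quasiconvexity}\label{quasiconvex}
Let $\Gamma \backslash \BB_1$ be the component of $\Sh_1(U)$ containing $Z_1^\circ$. Let $\tilde{Z} \subset \BB_1$ be a connected component of the preimage of $Z_1^\circ$, and $\Lambda \subset \Gamma$ its stabilizer, so that $\Lambda \backslash \tilde{Z} = Z_1^\circ$.

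\begin{quote}
{\em Claim:} There are $R_0, C_0$, depending only on $S$, such that for $R \geq R_0$ the closed convex hull of $\tilde{Z}$ lies within distance $C_0$ of $\tilde{Z}$.
\end{quote}

Take $x, x' \in \tilde{Z}$ at distance $d \leq R$, lying on colored hyperplanes $H, H'$. If $H = H'$ they are joined by a geodesic in $\tilde{Z}$. If not, Lemma \ref{separate}(b) shows that $H$ and $H'$ meet. Since $\sinh$ of the distance to a subspace is the length of the projection onto its normal space,
$$\sinh \mathrm{dist}(x, H \cap H') \leq D_0^{-1/2} \sinh \mathrm{dist}(x, H') \leq D_0^{-1/2} \sinh d.$$
So there is a point of $H \cap H'$ within $d + C$ of $x$, where $C$ depends only on $D_0$. Passing through that point, we join $x$ to $x'$ by a path in $\tilde{Z}$ of length at most $3d + 2C$.

Now take any two points of $\tilde{Z}$, and a shortest path in $\tilde{Z}$ between them. By what we just said, each of its subarcs of length $\leq R$ is a $(3, 2C)$-quasigeodesic in $\BB_1$. For $R$ large in terms of $C$, the local-to-global principle for quasigeodesics and their stability \cite[Ch.~3]{CDP} show that the path is at bounded Hausdorff distance from the geodesic with the same ends. The bound is independent of $R$, so $\tilde{Z}$ is uniformly quasiconvex. In pinched negative curvature, the convex hull of a quasiconvex set lies within a bounded distance of it, depending only on the constants \cite[\S 2.5]{Bowditch}. This proves the Claim.

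\subsection{Conclusion of the proof of Proposition \ref{persist}}\label{makeW}
Fix $R > \max(R_0, C_0 + 2)$. By the Claim, the hull of $\tilde{Z}$ has compact image in $\Lambda \backslash \BB_1$. Let $d$ be the distance to this image. Because the curvature is at most $-1$, the function $\sinh d$ satisfies $f'' \geq f$, in the weak sense, along unit speed geodesics. By Greene--Wu \cite{GW} it can be approximated within $1/10$, on the set $d > 0$, by a smooth function $\psi$ with positive definite Hessian. Choose a regular value $a \in (1,2)$ of $\psi$, and let $W$ be the component of $\{d = 0\} \cup \{\psi \leq a\}$ that contains $Z_1^\circ$. This is a convex manifold, contained in $\{d < 2\}$.

For $x \in \BB_1$ let $\nu_i(x) = \max(0, R - d_i(x))$, where $d_i$ is the distance to the nearest hyperplane of color $i$. These functions are $\Gamma$-invariant, and they have no common zero on $W$. By Lemma \ref{separate}(a), the ratios $\nu_i / \sum_k \nu_k$ are the barycentric coordinates of a map $\nu: W \to K$. It carries $Z_1^\circ \cap Z_1^i$ into the open star of the vertex $i$, and so induces the map \eqref{edge} on $Z_1^\circ$. A finite cover of $W$ restricts to a finite cover of $Z_1^\circ$, and we conclude by Lemma \ref{inject}. \qed

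\section{Closing up a convex manifold}\label{sec:close}

We now prove Proposition \ref{closeup}. We triangulate $L = \partial T$ and glue together copies of a large real hyperbolic manifold with corners, one for each top simplex. This gives a compact space with finitely many singular points, each of them a cone on $L$, and we replace the cones by copies of $T$. The metric is first constructed on Euclidean cones (\S \ref{cones}--\ref{slowlemma}), where the compatibility between strata is just a product decomposition.

\subsection{Cones}\label{cones}
Choose a smooth triangulation of $L$ and let $\LL$ be its barycentric subdivision. Its vertices are colored by $1, \dots, n$, each top simplex having one vertex of each color. We count $\emptyset$ as a simplex.

Let $C$ be the set of vectors $c = (c_v)$, indexed by the vertices, with $c_v \geq 0$ and with support a simplex. Write $\rho = |c|$ for the Euclidean norm. For a simplex $\sigma$, let $C_\sigma$ be the cone made in the same way from the link of $\sigma$; thus $C_\emptyset = C$. For $\sigma \subset \sigma'$ we have an open inclusion
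\begin{equation}\label{chart}
(0,\infty)^{\sigma' - \sigma} \times C_{\sigma'} \subset C_\sigma.
\end{equation}

\begin{theorem}[Ontaneda]\label{normal}
There are homeomorphisms $C_\sigma \simeq \R^{n - |\sigma|}$, for all $\sigma \neq \emptyset$, that preserve the norm and commute with dilations, such that the sets $(0,\infty)^\sigma \times C_\sigma$ form a smooth atlas on $C - \{0\}$, and the hypersurface $\rho = 1$ is diffeomorphic to $L$.
\end{theorem}

This is the existence of a normal smooth structure, diffeomorphic to the given one, on a smooth all-right spherical manifold: see \cite{OntanedaNS} and \cite[\S 7]{OntanedaRH}. We have merely taken the cone on Ontaneda's charts. Note that the maps \eqref{chart} are then smooth open embeddings (omitting the origin when $\sigma = \emptyset$), and that each $c_v$ is smooth wherever it is positive.

By Lemma \ref{funnel}, the interior of $T$ has a negatively curved metric which, outside a compact core $T_0 \simeq T$, takes the form
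\begin{equation}\label{end}
dr^2 + \sinh^2 r \cdot h \quad \mbox{on } [r_0, \infty) \times L.
\end{equation}
Putting $\rho = \sinh r$, we identify this end with $\{c \in C: \rho \geq \rho_0\}$, where $\rho_0 = \sinh r_0$. Write $\hat{T} = T_0 \cup \{\rho \geq \rho_0\}$ for the interior of $T$, viewed in this way.

\subsection{Slow metrics}
A metric $G$ on $C_\sigma$ (on $C - \{0\}$, if $\sigma = \emptyset$) is {\em $\epsilon$-slow} if, in polar coordinates,
$$G = d\rho^2 + \rho^2 h_t, \quad t = \log \rho, \qquad \mbox{with } |\dot{h}_t|, |\ddot{h}_t| \leq \epsilon,$$
the norms being taken with respect to $h_t$. In terms of the generator $\mathsf{e}$ of dilations, this says that $G(\mathsf{e}, \cdot) = \rho \, d\rho$, and that $(\mathrm{Lie}_{\mathsf{e}} - 2)^j G$ has $G$-norm at most $\epsilon$ for $j = 1,2$. From this second description we see that, if $G$ is $\epsilon$-slow, then so is the product metric $dw^2 + G$ on $(0,\infty) \times C_\sigma$.

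\begin{lemma}\label{slowlemma}
For any $\epsilon > 0$ there are $\epsilon$-slow metrics $G_\sigma$, one for each simplex $\sigma$, and $\delta \in (0,1)$ such that:
\begin{itemize}
\item[(a)] for each vertex $v$ of the link of $\sigma$, we have $G_\sigma = dc_v^2 + G_{\sigma \cup v}$ where $c_v > 1$;
\item[(b)] where $\rho < \delta$, the metric $G_\sigma$ is Euclidean if $\sigma \neq \emptyset$, and is $d\rho^2 + \rho^2 h$ if $\sigma = \emptyset$.
\end{itemize}
\end{lemma}

\begin{proof}
It is enough to achieve (a) with $1$ replaced by some constant $a$, since we can rescale at the end. We induct on $\dim C_\sigma$, the case of dimension $0$ being trivial.

The metrics $dc_v^2 + G_{\sigma \cup v}$ on the sets $\{c_v > a\}$ agree on overlaps: where $c_v, c_w > a$, both equal $dc_v^2 + dc_w^2 + G_{\sigma \cup v \cup w}$. So they define an $\epsilon$-slow metric $d\rho^2 + \rho^2 h_t$ on the region $\rho > a \sqrt{n}$. Fix $t_0$ with $e^{t_0} > a\sqrt{n}$. Replace $h_t$ by $h_{\gamma(t)}$, where $\gamma$ is smooth and nondecreasing, $\gamma(t) = t_0$ for $t \leq t_0$, and $\gamma(t) = t$ for $t \geq t_0 + 1$. This multiplies $\epsilon$ by at most an absolute constant.

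Next, as $t$ decreases from $t_0$, move linearly from $h_{t_0}$ to the round metric (or to $h$, if $\sigma = \emptyset$). These are two fixed metrics on a compact manifold, so the derivatives are as small as we like if we take long enough. The resulting $G_\sigma$ satisfies (b), and satisfies (a) with $a$ replaced by $e^{t_0+1}$. As there are only $n$ steps, we obtain the Lemma by starting with a smaller $\epsilon$.
\end{proof}

Fix these metrics, with $\epsilon$ as in Lemma \ref{curv}. Let $\lambda$ be a large parameter, with $\delta \lambda > 2\rho_0$, and let
$$G_\sigma^\lambda = d\rho^2 + \rho^2 h_{\log(\rho/\lambda)}$$
be the rescaling of $G_\sigma$. It satisfies (a) where $c_v > \lambda$, and (b) where $\rho < \delta\lambda$.

\subsection{The hyperbolic piece}\label{piece}
Let $\HH$ be real hyperbolic space, realized as a sheet of $(p,p) = -1$ for the form $p_1^2 + \dots + p_n^2 - \sqrt{2}\, p_0^2$. Let $\Gamma(N)$ be the principal congruence subgroup of level $N$ in the group of isometries of $\HH$ with entries in $\Z[\sqrt{2}]$. It is cocompact, and torsion-free for large $N$. A {\em wall of color $i$} is a $\Gamma(N)$-translate of the hyperplane $p_i = 0$. For $N$ large in terms of $\lambda$:
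\begin{quote}
$(*)$ Two walls that meet a common ball of radius $\sinh^{-1}(4\lambda)$ are equal if they have the same color, and orthogonal if not.
\end{quote}
This is the argument of Lemma \ref{separate} again. If $e, e'$ are the translates of the $i$th and $j$th basis vectors that define the walls, then $(e,e') \equiv \delta_{ij}$ modulo $N$, and $(e,e')$ is bounded at both real places. So $(e,e') = \delta_{ij}$; when $i=j$, this gives $e = e'$ because the conjugate form is definite.

By Sullivan's theorem \cite{Sullivan, Okun} there is a subgroup $\Gamma'$ of finite index in $\Gamma(N)$ for which $\Gamma' \backslash \HH$ is stably parallelizable. Let $\tilde{P}$ be the closure of a component of the complement of the walls, chosen to contain the point $p_1 = \dots = p_n = 0$. Let $P$ be its quotient by its stabilizer in $\Gamma'$. This is a compact manifold with corners, having at least one vertex.

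For $p \in \tilde{P}$, let $u_i(p)$ be $\sinh$ of the distance to the nearest wall of color $i$. Where $u_i < 4\lambda$, this wall is unique and locally constant. Let $e_i$ be its unit normal, pointing towards $\tilde{P}$, so that $u_i = (p, e_i)$. By $(*)$, those $e_i$ that are defined at a given point are orthonormal.

\subsection{The manifold $X$}\label{space}
Choose a smooth nondecreasing function $\theta$, with $\theta(u) = u$ for $u \leq 2\lambda$, that is constant for $u \geq 3\lambda$. For $c \in C$, write $c_{(i)}$ for the sum of its coordinates of color $i$; at most one of these is nonzero. Put
$$\bar{X} = \{ (c,p) \in C \times P : c_{(i)} = \theta(u_i(p)) \mbox{ for all } i\}.$$
This is the union of one copy of $P$ for each top simplex of $\LL$, glued along faces.

The subset $\rho < 2\lambda$ of $\bar{X}$ is a disjoint union of copies of $\{c \in C: \rho < 2\lambda\}$, one for each vertex of $P$. Indeed, for $(c,p)$ in this subset the $n$ walls $e_i^\perp$ meet in a point $o$, with $\sinh \mathrm{dist}(p,o) = \rho$, and by $(*)$ no other wall comes within $\sinh^{-1}(4\lambda)$ of $o$. Let $X^\circ$ be the subset $\rho \geq \rho_0$ of $\bar{X}$. We define $X$ by attaching a copy of $T_0$ to $X^\circ$ at each vertex. It is compact and connected.

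To give charts, let $I(\sigma)$ be the set of colors that do not occur in $\sigma$, and let $X_\sigma$ be the open set where
$$c_v > \lambda \ \ (v \in \sigma), \qquad u_i < 2\lambda \ \ (i \in I(\sigma)).$$
We include the copies of $T_0$ in $X_\emptyset$. The $X_\sigma$ cover $X$. On $X_\sigma \cap X^\circ$, let $c^\sigma \in C_\sigma$ consist of the coordinates of $c$ outside $\sigma$. After lifting $p$ locally to $\tilde{P}$, put
$$y_\sigma = p - \sum_{i \in I(\sigma)} u_i e_i = \sqrt{1 + |c^\sigma|^2} \cdot \bar{p}_\sigma.$$
Thus $\bar{p}_\sigma$ is the projection of $p$ to $\HH_\sigma$, the intersection of the walls $e_i^\perp$ for $i \in I(\sigma)$. We can recover $p$, and then $c$, from $(c^\sigma, \bar{p}_\sigma)$; and no walls other than these pass through $p$. So $(c^\sigma, \bar{p}_\sigma)$ is a local homeomorphism to $C_\sigma \times \HH_\sigma$. (For $\sigma = \emptyset$, the space $\HH_\sigma$ is a point, and we use $\hat{T}$ in place of $C$.)

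The intersection of two of the $X_\sigma$ lies in the set indexed by the union of the two simplices. So it suffices to compare charts for $\sigma \subset \sigma'$. In that case $c^\sigma$ and $c^{\sigma'}$ are related by \eqref{chart}, and we have the orthogonal decomposition
\begin{equation}\label{transition}
y_{\sigma'} = y_\sigma + \sum_{v \in \sigma' - \sigma} c_v \, e_{\mathrm{color}(v)}.
\end{equation}
The transition maps are therefore smooth in both directions, and $X$ is a closed smooth $n$-manifold containing $T_0$.

\subsection{The metric}
On $X_\sigma \cap X^\circ$ set
$$g = G^\lambda_\sigma + (dy_\sigma, dy_\sigma),$$
where the second term uses the Lorentzian form. By \eqref{transition} and Lemma \ref{slowlemma}(a), these definitions agree on overlaps. If we write $|c^\sigma| = \sinh r$, so that $y_\sigma = \cosh r \cdot \bar{p}_\sigma$, they become
\begin{equation}\label{warped}
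g = \underbrace{dr^2 + \sinh^2 r \cdot h_{\log(\sinh r/\lambda)}}_{g_\sigma} + \cosh^2 r \cdot g_{\HH_\sigma}.
\end{equation}
We check that this is a negatively curved Riemannian metric, for $\lambda$ large. There are three cases.
\begin{itemize}
\item[-] If $\sinh r < \delta\lambda$ and $\sigma \neq \emptyset$, then \eqref{warped} is the hyperbolic metric, by Lemma \ref{slowlemma}(b).
\item[-] If $\sinh r < \delta\lambda$ and $\sigma = \emptyset$, then \eqref{warped} is \eqref{end}. So it extends over $T_0$ with negative curvature.
\item[-] Otherwise $\delta \lambda \leq \sinh r \leq 2\sqrt{n}\lambda$, and $t = r - \log(2\lambda)$ stays in a fixed compact interval. There $g_\sigma = dt^2 + \lambda^2 e^{2t} h_t^\lambda$, where $h_t^\lambda \to h_t$ smoothly as $\lambda \to \infty$. By Lemma \ref{curv}, $g_\sigma$ is negatively curved and the level sets of $r$ are strictly convex; in particular $\cosh r$ has positive definite Hessian. A warped product with strictly convex warping function is negatively curved if its base and fiber are negatively curved or of dimension $\leq 1$ \cite[\S 7]{BO}. So $g$ is negatively curved.
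\end{itemize}
The size of $\lambda$ needed here depends only on the $G_\sigma$ and on $\rho_0$, not on $P$. Thus we may choose $\lambda$ first and $P$ afterwards.

\subsection{The tangent bundle}
The coordinate $c$, together with the identity on each copy of $T_0$, defines a map $c: X \to \hat{T}$. It is smooth: on $X_\sigma$, for $j \notin I(\sigma)$, the function $\theta(u_j)$ is locally either constant or equal to $\theta((y_\sigma, e_j))$. There is also a continuous map $X \to \Gamma' \backslash \HH$, given by $p$ on $X^\circ$, and extended over each copy of $T_0$ inside the ball around the corresponding vertex. Let $\mathcal{E}$ be the pullback of the flat bundle with fiber $\R^{n,1}$. That flat bundle is the sum of the tangent bundle of $\Gamma' \backslash \HH$ and a trivial line, so $\mathcal{E}$ is stably trivial. We shall produce an exact sequence
\begin{equation}\label{exact}
0 \longrightarrow TX \longrightarrow c^* T\hat{T} \oplus \mathcal{E} \longrightarrow X \times \R^{n+1} \longrightarrow 0.
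\end{equation}

The point to be careful about is that $p$ is not a smooth function on $X$; so we flatten it near the walls. Choose a smooth function $\beta$ with $0 \leq \beta(u) \leq u$, which vanishes for $u \leq 2\rho_0$ and equals $u$ for $u \geq \lambda$. The functions $b_i = \beta(c_{(i)})$, extended by zero over $T_0$, are smooth on $\hat{T}$. Extend $\rho^2$ to a smooth function $f \geq 0$ on $\hat{T}$, and on the copy of $T_0$ at the vertex $o$ put $y_\emptyset = \sqrt{1+f} \cdot o$. By \eqref{transition}, the formula
$$q = y_\sigma + \sum_{i \in I(\sigma)} b_i e_i \quad \mbox{on } X_\sigma$$
defines a smooth section of $\mathcal{E}$. Both $c^\sigma$ and $y_\sigma$ are smooth functions of $(c,q)$. So $(dc, dq)$ is injective; this is the first map of \eqref{exact}.

The pair $(c,q)$ satisfies the $n+1$ equations
$$b_i(c) = \theta((q,e_i)) \quad (1 \leq i \leq n), \qquad (q,q) + 1 + f(c) - \sum_i b_i(c)^2 = 0,$$
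where $\theta((q,e_i))$ is read as a constant wherever $u_i > 3\lambda$. Their differentials define the second map of \eqref{exact}, and the composite is zero. To see that the second map is onto, work on $X_\sigma$. Varying $c_v$, for $v \in \sigma$, affects only the equation indexed by the color of $v$. Modulo those equations, varying $q$ in the direction $y_\sigma$ affects only the last one. Modulo that also, varying $q$ in the direction $e_i$, for $i \in I(\sigma)$, affects only the $i$th. In each case the derivative is nonzero. Exactness of \eqref{exact} now follows by counting ranks.

So $TX$ is stably isomorphic to $c^* T\hat{T}$, and part (i) of Proposition \ref{closeup} is proved.

\subsection{Conclusion of the proof of Proposition \ref{closeup}}
In the situation of (ii), $\partial T$ and $\partial T'$ have smooth triangulations by the same complex. So we may use the same $\LL$ for both. The charts of Theorem \ref{normal} and the metrics $G_\sigma$ will differ, but we can take the same $\rho_0$, and then one $\lambda$ that is large enough for both, and then the same $P$ and $\theta$. The topological space $X^\circ$ is then the same in the two cases, and it is connected. By van Kampen's theorem, attaching the copies of $T_0$, or of $T_0'$, does not change its fundamental group. Therefore $\pi_1 X \simeq \pi_1 X^\circ \simeq \pi_1 X'$. \qed

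\appendix

\section{Curvature computations}

We collect here the three facts of Riemannian geometry that were used in the text.

\begin{lemma}\label{curv}
There is $\epsilon = \epsilon(n) > 0$ with the following property. Let $h_t$ be a smooth family of metrics on a closed manifold of dimension less than $n$, for $t$ in a compact interval, with $|\dot{h}_t|, |\ddot{h}_t| \leq \epsilon$. Suppose that $h_t^\lambda \to h_t$, with all derivatives in all variables, as $\lambda \to \infty$. Then for large $\lambda$ the metric $dt^2 + \lambda^2 e^{2t} h_t^\lambda$ is negatively curved, and the level sets of $t$ have positive definite shape operator.
\end{lemma}

\begin{proof}
The shape operator is $A = 1 + \frac{1}{2} (h_t^\lambda)^{-1} \dot{h}_t^\lambda$, so $A = 1 + O(\epsilon)$ and $\dot{A} = O(\epsilon)$. Work in an orthonormal frame containing $\partial_t$. The radial curvature operator is $-\dot{A} - A^2$. By the Gauss equation, the tangential part of the curvature is $-A \wedge A$ plus the intrinsic curvature of the level set, which is $O(\lambda^{-2})$. By the Codazzi equation, the remaining components are tangential derivatives of $A$, which are $O(\lambda^{-1})$. So the curvature tensor is within $O(\epsilon) + O(\lambda^{-1})$ of that of constant curvature $-1$, and the first implied constant depends only on $n$.
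\end{proof}

\begin{lemma}\label{funnel}
The interior of a convex manifold $(T,g)$ has a negatively curved metric which, outside a compact core diffeomorphic to $T$, equals $dr^2 + \sinh^2 r \cdot h$ on $[r_0, \infty) \times \partial T$, for some metric $h$ on $\partial T$.
\end{lemma}

\begin{proof}
Let $s$ be the distance to the boundary. Near the boundary $s$ is smooth and concave, and $g = ds^2 + g_s$. Let $\varphi$ be a smooth, concave, nondecreasing function of $s$ that equals $s$ near $s=0$, and is constant outside this collar. Then $\Hess \, \varphi \leq 0$. On the plane spanned by $g$-orthonormal vectors $x,y$, the curvature of $\varphi^{-2} g$ is
$$\varphi^2 \sec_g(x,y) + \varphi \big( \Hess \, \varphi(x,x) + \Hess \, \varphi(y,y) \big) - |d\varphi|^2 < 0.$$
Putting $s = e^{-r}$, this metric is $dr^2 + e^{2r} g_s$ for large $r$. Let $h = 4g_0$, and pass from $e^{2r} g_s$ to $\sinh^2 r \cdot h$ by a fixed cutoff function on $[r_0 - 1, r_0]$. For large $r_0$ the curvature on that interval is negative, by Lemma \ref{curv} with $t = r - r_0$, $\lambda = e^{r_0}$ and $h_t = g_0$. Beyond it, the curvature is a convex combination of $-1$ and numbers $(\sec_h - \cosh^2 r)/\sinh^2 r$, and so is also negative.
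\end{proof}

\begin{lemma}\label{bundle}
Let $W$ be a convex manifold. The disc bundle of any vector bundle over $W$, with corners rounded, carries a metric that makes it a convex manifold.
\end{lemma}

\begin{proof}
Extend $W$ and the bundle slightly past the boundary. A fiber metric and a compatible connection give a metric $g_0 = g_H + g_V$ on the total space, the sum of its horizontal and vertical parts. The zero section and the fibers are totally geodesic. Let $f = |v|^2/2$, where $v$ is the fiber coordinate; then $\Hess_{g_0} f = g_V$. Put $g = e^{2\mu f} g_0$.

At a point of the zero section, for orthonormal $x,y$,
$$\sec_g(x,y) = \sec_{g_0}(x,y) - \mu \big( g_V(x,x) + g_V(y,y) \big).$$
The first term is negative on horizontal planes. By compactness we can fix $\mu$ so large that $g$ is negatively curved along $W$, and so in a neighborhood of $W$.

It remains to find a small neighborhood with strictly convex boundary. For small $|v|$,
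$$\Hess_g f = g_V - 2\mu \, df^2 + \mu |v|^2 g_0 \geq \tfrac{1}{2} g_V + \mu |v|^2 g_0.$$
Near $\partial W$ let $\psi$ be the exponential of the outward signed distance to $\partial W$. It has positive definite Hessian on the base. Its pullback to the total space therefore satisfies $\Hess_g \psi \geq \kappa g_H - C |v| g_0$, for constants $\kappa, C > 0$. Let $\alpha$ be a smooth convex function that is zero on $(-\infty, 1]$ and positive elsewhere. Put $\Phi = \alpha(\psi) + f$, where the first term is extended by zero over $W$. For small $\eta > 0$, on the level set $\Phi = \eta$ we have
$$\Hess_g \Phi \geq \tfrac{\kappa}{2} \alpha'(\psi) g_H + \tfrac{1}{4} g_V + \mu |v|^2 g_0.$$
At each point of this level set, either $v \neq 0$ or $\alpha'(\psi) > 0$. In both cases $d\Phi \neq 0$ and the right side is positive definite. So $\{\Phi \leq \eta\}$, which is the disc bundle with corners rounded, is a convex manifold.
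\end{proof}

\begin{thebibliography}{99}

\bibitem{Anderson} M.~T. Anderson, Metrics of negative curvature on vector bundles, {\em Proc. Amer. Math. Soc.} 99 (1987).

\bibitem{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, {\em Th\'eorie des topos et cohomologie \'etale des sch\'emas} (SGA 4), tome 3, Lecture Notes in Math. 305, Springer, 1973.

\bibitem{BasuBiswas} S. Basu and A. Biswas, Exotic structures on hyperbolic manifolds via the EO-theory of projective spaces, arXiv:2610.10070.

\bibitem{Belegradek} I. Belegradek, An assortment of negatively curved ends, {\em J. Topol. Anal.} 5 (2013).

\bibitem{BO} R.~L. Bishop and B. O'Neill, Manifolds of negative curvature, {\em Trans. Amer. Math. Soc.} 145 (1969).

\bibitem{Bowditch} B.~H. Bowditch, Geometrical finiteness with variable negative curvature, {\em Duke Math. J.} 77 (1995).

\bibitem{Brumfiel} G. Brumfiel, On the homotopy groups of BPL and PL/O, {\em Ann. of Math.} 88 (1968).

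\bibitem{CD} R. Charney and M.~W. Davis, Strict hyperbolization, {\em Topology} 34 (1995).

\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, {\em G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{FJexotic} F.~T. Farrell and L.~E. Jones, Negatively curved manifolds with exotic smooth structures, {\em J. Amer. Math. Soc.} 2 (1989).

\bibitem{FJrigid} F.~T. Farrell and L.~E. Jones, Topological rigidity for compact non-positively curved manifolds, {\em Proc. Sympos. Pure Math.} 54, Part 3 (1993).

\bibitem{FJcomplex} F.~T. Farrell and L.~E. Jones, Complex hyperbolic manifolds and exotic smooth structures, {\em Invent. Math.} 117 (1994).

\bibitem{GW} R.~E. Greene and H. Wu, $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions, {\em Ann. Sci. \'Ecole Norm. Sup.} 12 (1979).

\bibitem{GT} M. Gromov and W. Thurston, Pinching constants for hyperbolic manifolds, {\em Invent. Math.} 89 (1987).

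\bibitem{SGA1} A. Grothendieck, {\em Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Kasilingam} R. Kasilingam, Smooth and PL-rigidity problems on locally symmetric spaces, arXiv:1510.04140.

\bibitem{KS} R.~C. Kirby and L.~C. Siebenmann, {\em Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, 1977.

\bibitem{LR1} J.-F. Lafont and L. Ruffoni, Special cubulation of strict hyperbolization, {\em Invent. Math.} 236 (2024).

\bibitem{LR2} J.-F. Lafont and L. Ruffoni, Relative cubulation of relative strict hyperbolization, with an appendix by D. Groves and J. Manning, arXiv:2304.14946.

\bibitem{Liu} Y. Liu, Fourier--Jacobi cycles and arithmetic relative trace formula, {\em Camb. J. Math.} 9 (2021).

\bibitem{Millson} J.~J. Millson, On the first Betti number of a constant negatively curved manifold, {\em Ann. of Math.} 104 (1976).

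\bibitem{Milne} J.~S. Milne, Canonical models of (mixed) Shimura varieties and automorphic vector bundles, in {\em Automorphic forms, Shimura varieties, and $L$-functions}, Vol. I, Academic Press, 1990.

\bibitem{MilneSuh} J.~S. Milne and J. Suh, Nonhomeomorphic conjugates of connected Shimura varieties, {\em Amer. J. Math.} 132 (2010).

\bibitem{Milnor} J. Milnor, Microbundles, I, {\em Topology} 3, suppl. 1 (1964).

\bibitem{Okun} B. Okun, Nonzero degree tangential maps between dual symmetric spaces, {\em Algebr. Geom. Topol.} 1 (2001).

\bibitem{OntanedaPL} P. Ontaneda, Hyperbolic manifolds with negatively curved exotic triangulations in dimension six, {\em J. Differential Geom.} 40 (1994).

\bibitem{OntanedaNS} P. Ontaneda, Normal smoothings for smooth cube manifolds, {\em Asian J. Math.} 20 (2016).

\bibitem{OntanedaRH} P. Ontaneda, Riemannian hyperbolization, {\em Publ. Math. Inst. Hautes \'Etudes Sci.} 131 (2020).

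\bibitem{OpenAI} OpenAI, A torsion-free hyperbolic group that is not residually finite, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Schreve} K. Schreve, The strong Atiyah conjecture for virtually cocompact special groups, {\em Math. Ann.} 359 (2014).

\bibitem{SerreCG} J.-P. Serre, {\em Cohomologie galoisienne}, Lecture Notes in Math. 5, Springer, 1964.

\bibitem{SerreConj} J.-P. Serre, Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes, {\em C. R. Acad. Sci. Paris} 258 (1964).

\bibitem{Sullivan} D. Sullivan, Hyperbolic geometry and homeomorphisms, in {\em Geometric topology (Athens, Ga., 1977)}, Academic Press, 1979.

\bibitem{WallThick} C.~T.~C. Wall, Classification problems in differential topology, IV: Thickenings, {\em Topology} 5 (1966).

\bibitem{WallBook} C.~T.~C. Wall, {\em Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.

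\bibitem{Yau} S.-T. Yau, Problem section, in {\em Seminar on Differential Geometry}, Ann. of Math. Studies 102, 1982.

\end{thebibliography}

\end{document}
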